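\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\Ent}{\mathsf S}
\newcommand{\MI}{\mathsf I}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spn}{sp}
\DeclareMathOperator{\kl}{kl}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\sgn}{sgn}

\title{Sparsifying Cayley Graphs at the Gilbert--Varshamov Bound}
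\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hsieh, Lee, Mohanty, Putterman, and Zhang, and independently Basu, Kothari, Liu, and Meka, showed that Cayley graphs over any finite group $G$ have $(1\pm\eps)$ spectral sparsifiers with $\mathrm{polylog}(|G|)/\eps^2$ re-weighted generators. We study the worst-case number of generators, including its leading constant.

As $\eps\to0$, we show that $(8+o(1))\ln|G|/\eps^2$ generators suffice over every group, and that $(2+o(1))\ln|G|/\eps^2$ suffice over abelian groups. At the other end of the range, $(1+\delta)\log_2|G|$ generators suffice over every group, with a condition number that depends only on $\delta$. The weights of the input graph are arbitrary.

We also prove that, for each fixed $\eps$, a random Cayley graph over $\F_2^k$ has no sparsifier that beats the Gilbert--Varshamov bound. Hence the constants $2$ and $1$ are optimal, and the constant $8$ is optimal up to a factor of $4$. In particular, $k$-dimensional binary linear codes have sparsifiers of size $(2\ln2+o(1))k/\eps^2$, and this is sharp.
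\end{abstract}

\section{Introduction}

Sparsification replaces a graph by a small re-weighted subgraph with nearly the same cuts \cite{BK96} or nearly the same Laplacian \cite{BSS09}. When the input is a Cayley graph, one would like the output to be a Cayley graph as well, so that a short list of generators describes it. Khanna, Putterman, and Sudan \cite{KPS24} introduced this problem and showed that over $\F_2^k$ it is equivalent to sparsifying binary linear codes.

Let $G$ be a finite group. For $x\in G$, let $A_x$ be the permutation matrix whose $(u,v)$ entry is $1$ when $u^{-1}v=x$. Put $L_s=\Id-\frac12(A_s+A_{s^{-1}})$. Since $L_s=L_{s^{-1}}$, we count $\{s,s^{-1}\}$ as one generator. A weighted Cayley graph is then a vector $w\in\R_{\ge0}^T$, where $T\subseteq G\setminus\{1\}$ contains at most one element of each inverse pair. Its \emph{Cayley Laplacian} is $L(w)=\sum_{s\in T}w_sL_s$, and its \emph{size} is the size of the support of $w$.

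\begin{definition}
An \emph{$\eps$-sparsifier} of $w$ is a vector $w'\ge0$, supported inside the support of $w$, with
\[(1-\eps)L(w)\preceq L(w')\preceq(1+\eps)L(w).\]
We write $\spn(G,\eps)$ for the least $m$ such that every weighted Cayley graph over $G$ has an $\eps$-sparsifier of size at most $m$.
\end{definition}

The main theorem of Hsieh, Lee, Mohanty, Putterman, and Zhang \cite{HLMPZ26} gives sparsifiers of size $O(\log^5|G|/\eps^2)$ for polynomially bounded weights. Basu, Kothari, Liu, and Meka \cite{BKLM26} obtained $O(\log^4|G|/\eps^2)$ for unweighted graphs. For abelian groups, Basu, Kothari, Meka, and Tudose \cite{BKMT26}, building on Reis and Rothvoss \cite{RR26}, proved $\spn(G,\eps)=O(\log|G|/\eps^2)$ with an unspecified constant.

The complete graph provides a precise benchmark. Let
\[I(\eps)=\tfrac{1+\eps}2\ln(1+\eps)+\tfrac{1-\eps}2\ln(1-\eps),\]
so that $I(\eps)\sim\eps^2/2$ as $\eps\to0$ and $I(\eps)\to\ln2$ as $\eps\to1$. A sharp form of the Alon--Roichman theorem \cite{AR94,CM08} says that $(1+o(1))\ln|G|/I(\eps)$ random elements sparsify the complete graph on $G$. Over $\F_2^k$ this is the Gilbert--Varshamov bound for $\eps$-balanced codes. This raises the following question.

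\begin{quote}
\emph{Can every Cayley graph be sparsified down to the Gilbert--Varshamov bound, and is that the limit?}
\end{quote}

\subsection{Our Results}

Our first result concerns small $\eps$.

\begin{theorem}\label{thm:main}
For every $\delta>0$ there is $\eps_0>0$ such that, for every finite group $G$ and every $0<\eps\le\eps_0$,
\[\spn(G,\eps)\le(8+\delta)\frac{\ln|G|}{\eps^2},\qquad\text{and}\qquad \spn(G,\eps)\le(2+\delta)\frac{\ln|G|}{\eps^2}\quad\text{if $G$ is abelian.}\]
\end{theorem}

By monotonicity, $\spn(G,\eps)=O(\log|G|/\eps^2)$ for all $\eps\in(0,1)$. As $\eps\to1$, we reach the benchmark on every group.

\begin{theorem}\label{thm:ultra}
For every $\delta>0$ there is $\eps<1$ such that $\spn(G,\eps)\le(1+\delta)\log_2|G|$ for every finite group $G$.
\end{theorem}

Whether the complete graph on $\F_2^k$ has uniformly weighted sparsifiers that beat the benchmark by a constant factor is a long-standing question in coding theory. For worst-case Cayley graphs, we show that no choice of weights beats it.

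\begin{theorem}\label{thm:lower}
Fix $\eps,\delta\in(0,1)$. For all large $k$, the group $G=\F_2^k$ satisfies
\[\spn(G,\eps)\ge(1-\delta)\frac{\ln|G|}{I(\eps)}.\]
\end{theorem}

Thus the worst case is $(1+o(1))\ln|G|/I(\eps)$ over abelian groups as $\eps\to0$, and over all groups as $\eps\to1$. The following consequences are derived in Section~\ref{sec:cor}.

\begin{corollary}\label{cor:codes}
As $\eps\to0$, every $k$-dimensional binary linear code has a $(1\pm\eps)$ code sparsifier with $(2\ln2+o(1))k/\eps^2$ coordinates, and $2\ln2$ is optimal. Every weighted graph on $k$ vertices has a $(1\pm\eps)$ cut sparsifier with $(2\ln2+o(1))k/\eps^2$ edges.
\end{corollary}

Here $2\ln2<1.39$. For comparison, the construction of \cite{BSS09} uses about $4k/\eps^2$ edges, and the Ramanujan bound corresponds to $2k/\eps^2$ edges. Chen, Shi, and Trevisan \cite{CST22} showed that cut sparsifiers of the clique can beat the Ramanujan bound. The corollary does so for every graph.

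\begin{remark}[What remains open]
We expect the constant $2$ to be correct for non-abelian groups too, but we prove only that the worst-case constant lies in $[2,8]$. The factor of $4$ is lost in Lemma~\ref{lem:key} and nowhere else. For fixed intermediate $\eps$, we do not know whether Theorem~\ref{thm:lower} is tight. Our proofs establish existence; unlike \cite{HLMPZ26,BKLM26,BKMT26}, we make no claim about running time.
\end{remark}

\paragraph{Related techniques.}
The abelian half of Lemma~\ref{lem:key} uses the invariance of complex noise under multiplication by a character, which is the central observation of \cite{BKMT26}. Our entropy arguments are close in spirit to the bounds for random access codes and locally decodable codes in \cite{Nay99,KdW04}. The Lindeberg comparison of free energies follows \cite{Cha06}. The doubling argument in Section~\ref{sec:lower} comes from the theory of covering codes \cite{DP86}. Splitting into weight classes and sparsifying repeatedly are standard.

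\subsection{Technical Overview}

We test Laplacians against positive definite functions $f$ on $G$. The value of $L_s$ on $f$ is $1-f(s)$. Each $f$ has an entropy between $0$ and $\ln|G|$, and multiplying by another positive definite function cannot lower that entropy.

\paragraph{Bounding the response to noise.}
Suppose we sample generators and then adjust the weights slightly. We show that this can fail only if some family $f_g$, indexed by a Gaussian vector $g$, stays close to its mean while $f_g(s)$ is correlated with $g_s$. Let $\nu_s$ be this correlation divided by the mean of $1-f_g(s)$. The appropriate sampling probability for $s$ is $\nu_s^2/\eps^2$, so we need to bound $\sum_s\nu_s^2$.

For a general group, we keep multiplying by infinitesimal powers of $f_g$ while slowly re-randomizing $g$. Multiplication records information about $g$, and re-randomization turns that information into entropy. The total gain is at least $\frac18\sum_s\nu_s^2$, and it cannot exceed $\ln|G|$. For an abelian group, we instead multiply the noise by the character that is best aligned with it. This changes the law of the noise by relative entropy at most $\ln|G|$, and a transportation inequality gives the constant $2$.

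\paragraph{From the bound to a sparsifier.}
Halving the generators repeatedly would lose a constant factor, so we sample only once at the final scale. One minimax argument chooses the probabilities, and a second chooses the adjustment. Generators with very different weights use disjoint parts of the entropy budget. The outcome is a sparse graph plus a remainder of small weight, which we remove by induction.

\section{Cayley Graph Sparsification}

Assume $|G|\ge2$. Set $c=2$ if $G$ is abelian and $c=8$ otherwise. For $f:G\to\R$, put $\rho_f=|G|^{-1}\sum_xf(x)A_x$. Let $\cP$ be the compact convex set of those $f$ for which $\rho_f$ is a density matrix, that is, symmetric, positive semidefinite, and of trace $1$. For $f\in\cP$ and a Cayley Laplacian $H$, define
\[\Ent(f)=-\tr\rho_f\ln\rho_f,\qquad \cE_H(f)=\tr\rho_fH,\qquad \Phi(H)=\ln\tr e^{-H}.\]
Then $0\le\Phi(H)\le\ln|G|$, and $\Phi$ is decreasing in the order $\preceq$. We write $D(\rho\|\omega)=\tr\rho(\ln\rho-\ln\omega)$. We write $\kl(a\|b)$ for the relative entropy between $\pm1$ random variables with means $a$ and $b$.

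We use the following properties. The entropy inequalities behind them can be found in \cite{Wat18}.
\begin{enumerate}
\item[(P1)] For $f\in\cP$ we have $|f|\le1$ and $\tr\rho_fL_s=1-f(s)$. For real $y$, we have $L(y)\succeq0$ if and only if $\tr\rho_fL(y)\ge0$ for all $f\in\cP$. Indeed, each normalized spectral projection of $L(y)$ has the form $\rho_f$.
\item[(P2)] By the Schur product theorem, $ff'$ and $e^{-t(1-f)}$ lie in $\cP$ whenever $f,f'\in\cP$ and $t\ge0$. Also, $\cE_H(ff')\le\cE_H(f)+\cE_H(f')$ and $\cE_H(e^{-t(1-f)})\le t\,\cE_H(f)$.
\item[(P3)] $\Ent(ff')\ge\Ent(f)$ and $\lambda_{\min}(\rho_{ff'})\ge\lambda_{\min}(\rho_f)$. Indeed, entrywise multiplication by $|G|\rho_{f'}$ is a unital quantum channel.
\item[(P4)] $D(\rho_{f'}\|\rho_f)\ge\kl(f'(s)\|f(s))$, by data processing for the measurement $\{L_s/2,\Id-L_s/2\}$. Expanding to second order gives $-\Ent''(f)[h,h]\ge h(s)^2/(1-f(s)^2)$ when $\rho_f\succ0$ and $s\ne1$.
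\item[(P5)] Let $\omega\succ0$ be a density matrix, let $\beta>0$, and let $\Gamma$ be continuous and concave on $\cP$. For $x\in\R^T$, let $f^x$ maximize $\ip xf+\Gamma(f)-D(\rho_f\|\omega)/\beta$. Then $x\mapsto f^x$ is Lipschitz, and $0\le\partial f^x(s)/\partial x_s\le\beta$ almost everywhere. Indeed, Pinsker's inequality makes $-\Ent$ $1$-strongly convex in the trace norm, so $\|f^x-f^{x'}\|_\infty^2\le\beta\ip{x-x'}{f^x-f^{x'}}$.
\end{enumerate}

We also use four classical results. Below, $g$ is a standard Gaussian vector.
\begin{itemize}
\item \emph{Minimax} \cite{Sio58}. Suppose a function on a product of two convex sets is continuous and convex in the first variable and affine in the second, and the first set is compact. Then $\min\sup=\sup\min$.
\item \emph{Transportation} \cite{Tal96}. If the law of $y$ has relative entropy at most $J$ with respect to the law of $g$, there is a coupling with $\E\|y-g\|_2^2\le2J$.
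\item \emph{Sudakov's inequality} \cite{Ver18}. A set $X$ contains a Euclidean $r$-net $\mathcal N$ with $r\sqrt{\ln|\mathcal N|}=O(\E\sup_{x\in X}\ip gx)$.
\item \emph{Convex concentration} \cite{Ver18}. A convex $1$-Lipschitz function of independent variables in $[-1,1]$ is $O(1)$-subgaussian about its mean.
\end{itemize}

We first treat weights in a bounded range. Fix a small enough $\eta>0$ and any $R\ge1$, and put
\[K=\eta^{-6},\qquad\theta_0=\frac{\eps^2}{KR},\qquad\theta_1=K\eps^2.\]
Constants in $O(\cdot)$ are absolute, while constants in $O_*(\cdot)$ may depend on $\eta$ and $R$.

\begin{proposition}\label{prop:window}
Let $\eps\le\eps_0(\eta,R)$. Let $w\in[1,R]^T$ and $M=|T|\ge1$, and let $H\succeq L(w)$ be a Cayley Laplacian. Put $\Delta=\Phi(\theta_0H)-\Phi(\theta_1H)$. Then there is $w'\in\R_{\ge0}^T$ with
\[\pm L(w'-w)\preceq(1+2\eta)\eps H\qquad\text{and}\qquad\#\{s:w'_s>2\eta w_s\}\le c\Delta/\eps^2+O(\eta M).\]
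\end{proposition}

We may assume $\Delta\le\eps^2M$, since otherwise $w'=w$ works. Write $\cE=\cE_H$. Define density matrices $\omega\propto e^{-\theta_0H}$ and $\rho_\phi\propto e^{-\theta_1H}$, and put $D(f)=D(\rho_f\|\omega)\ge0$. A direct computation gives
\[D(f)+\Ent(f)-\Ent(\phi)=\Delta+\theta_0\cE(f)-\theta_1\cE(\phi).\]
Taking $f=\phi$ yields the first of the two bounds
\begin{equation}\label{eq:budget}
\cE(\phi)\le2M/K,\qquad D(f)+\Ent(f)-\Ent(\phi)\le\Delta+\theta_0\cE(f).
\end{equation}
Let $T_0=\{s\in T:\phi(s)\ge1-\eta\}$. By \eqref{eq:budget}, $|T\setminus T_0|\le\eta M$. We leave the generators outside $T_0$ unchanged. In Sections~\ref{sec:key} and~\ref{sec:bounded}, sums over $s$, norms, and inner products range over $T_0$.

\subsection{Bounding the Response to Gaussian Noise}\label{sec:key}

Let $\Lambda=KR/\sqrt\eta$, and let $\delta_0>0$ be small enough in terms of $\eta$ and $R$. From now on $g$ is a standard Gaussian vector in $\R^{T_0}$, and $\partial_s=\partial/\partial g_s$.

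\begin{definition}
A \emph{response} is a Lipschitz map $g\mapsto f_g\in\cP$ such that $0\le\partial_sf_g(s)\le\Lambda\eps$ almost everywhere for each $s$, and $\sum_s\sigma_s^2\le\delta_0M$, where $\sigma_s^2=\Var f_g(s)$.
\end{definition}

The responses form a convex set. To a response we associate the quantities
\begin{gather*}
\kappa_s=\E\,g_sf_g(s)=\E\,\partial_sf_g(s),\qquad\bar\cE=\E\,\cE(f_g)+\frac{2M}K,\qquad\ell_0=\frac{\eta\bar\cE}{MR},\\
\ell_s=\E[1-f_g(s)]+1-\phi(s)+\ell_0,\qquad\nu_s=\kappa_s/\ell_s.
\end{gather*}
Note that $0\le\kappa_s\le\Lambda\eps$, that $1/\ell_s\le1/\ell_0=O_*(1)$, and that
\begin{equation}\label{eq:cost}
\sum_sw_s\ell_s\le(1+\eta)\bar\cE.
\end{equation}

\begin{lemma}\label{lem:key}
Every response satisfies $N:=\sum_s\nu_s^2\le c\Delta+O(\eta\eps^2M)$.
\end{lemma}

\begin{proof}
\textbf{General groups.} We prove that
\begin{equation}\label{eq:eighth}
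(\tfrac18-2\eta)N\le\Delta+\eta\eps^2M+O_*(\eps^2)\sum_s\sigma_s.
\end{equation}
This suffices, because $\sum_s\sigma_s\le\sqrt{\delta_0}M$ and $\Delta\le\eps^2M$. The inequality is preserved under uniform limits. After convolving with a narrow Gaussian, we may therefore assume that $f_g$ is smooth in $g$ with bounded derivatives.

Let $g(t)$ be the stationary Ornstein--Uhlenbeck process with generator $\mathcal L=\sum_s2\ell_s(\partial_s^2-g_s\partial_s)$. Define, pointwise on $G$,
\[F_t=F_{t,g}=\phi\cdot\E\Big[\exp\Big(-\int_0^t(1-f_{g(u)})\,du\Big)\Bigm|g(0)=g\Big].\]
By (P2), $F_t\in\cP$. By (P3), $\rho_{F_t}\succeq\lambda_{\min}(\rho_\phi)\Id$, so $\Ent$ is smooth with bounded derivatives on the range of $F$. The Feynman--Kac formula gives $\partial_tF_t=\mathcal LF_t-(1-f_g)F_t$. By (P3), the second term cannot decrease the entropy. Gaussian integration by parts and (P4) therefore give
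\begin{equation}\label{eq:production}
\frac d{dt}\E\,\Ent(F_t)\ge-\sum_s2\ell_s\,\E\,\Ent''(F_t)[\partial_sF_t,\partial_sF_t]\ge\sum_s2\ell_s\,\E\frac{(\partial_sF_t(s))^2}{1-F_t(s)^2}.
\end{equation}

Fix $s$ and write $y=e^{-2\ell_st}$. Since $\partial g_s(u)/\partial g_s(0)=e^{-2\ell_su}$,
\[\E\,\partial_sF_t(s)=\phi(s)\,\E\Big[e^{-\int_0^t(1-f_{g(u)}(s))du}\int_0^te^{-2\ell_su}(\partial_sf)_{g(u)}(s)\,du\Big].\]
The first factor inside the expectation is within $t\sigma_s$, in $L^1$, of the constant $e^{-t\E[1-f_g(s)]}\ge\sqrt y$. The second factor lies in $[0,t\Lambda\eps]$ and has mean $\nu_s(1-y)/2$. Hence
\[\E\,\partial_sF_t(s)\ge(1-\eta)\frac{\nu_s}2\sqrt y\,(1-y)-\Lambda\eps\sigma_st^2.\]
By Jensen's inequality, $\E F_t(s)\ge(1-\eta)\sqrt y$, and so $\E[1-F_t(s)^2]\le1-y+2\eta$. Applying $X^2/V\ge2vX-v^2V$ with $v=\nu_s\sqrt y/2$, we obtain
\[\E\frac{(\partial_sF_t(s))^2}{1-F_t(s)^2}\ge\nu_s^2\,y\Big(\frac{1-y}4-\eta\Big)-\nu_s\Lambda\eps\sigma_st^2e^{-\ell_st}.\]

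Now integrate \eqref{eq:production} up to time $\tau=1/(\eta\ell_0)$, at which $y\le\eta$. Since $2\ell_sy\,dt=-dy$, the main term contributes at least $\nu_s^2\big((1-\eta)^2/8-\eta\big)\ge\nu_s^2(\frac18-2\eta)$. The error term is at most $4\nu_s\Lambda\eps\sigma_s/\ell_s^2=O_*(\eps^2\sigma_s)$.

On the other hand, $F_0=\phi$, and (P2) gives $\E\,\cE(F_\tau)\le\cE(\phi)+\tau\bar\cE\le2MR/\eta^2$. By \eqref{eq:budget}, $\E\,\Ent(F_\tau)-\Ent(\phi)\le\Delta+\eta\eps^2M$. This proves \eqref{eq:eighth}.

\medskip\noindent\textbf{Abelian groups.} Assume $N\ge\eta\eps^2M$, as otherwise we are done. The eigenvalues of $\rho_f$ form a probability distribution $\hat f$ on the characters of $G$. It has Shannon entropy $\Ent(f)$, and $\E_{\chi\sim\hat f}\,\chi(x)=f(x)$. Write $\cE(\chi)$ for the eigenvalue of $H$ on $\chi$. Put $b_s=\nu_s/\ell_s$ and $\mu=\eta N/\bar\cE$.

Let $\zeta\in\mathbb C^{T_0}$ have independent standard Gaussian real and imaginary parts. Consider random characters $\chi$, coupled with $\zeta$, whose conditional Shannon entropy satisfies $\Ent(\chi\mid\zeta)\ge\Ent(\phi)$. Among them, choose one that maximizes
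\[\mathcal J(\chi)=\E\big[\ip by-\mu\,\cE(\chi)\big],\qquad\text{where }y_s=\Rea(\zeta_s\chi(s)).\]
A maximizer exists by weak compactness, since conditional entropy is concave in the conditional law.

Let $\MI$ be the mutual information between $\zeta$ and $\chi$. Multiplication by a fixed character preserves the law of $\zeta$. So, by convexity and data processing, the law of $y$ has relative entropy at most $\MI$ with respect to the law of $g$. On an extension of the probability space, we can therefore realize $g$ with $\E\|y-g\|_2^2\le2\MI$.

Given $(\zeta,\chi,g)$, draw $\chi'$ from $\widehat{\phi f_g}$. By (P3),
\[\Ent(\chi\chi'\mid\zeta)\ge\Ent(\chi'\mid\zeta,\chi,g)=\E\,\Ent(\phi f_g)\ge\Ent(\phi).\]
Hence $\mathcal J(\chi\chi')\le\mathcal J(\chi)$. As in (P2), $\E\,\cE(\chi\chi')\le\E\,\cE(\chi)+\bar\cE$. It follows that
\[0\le\E\sum_sb_sy_s\big(1-\phi(s)f_g(s)\big)+\eta N.\]
Split $y$ as $g+(y-g)$. The first part contributes $-\sum_sb_s\phi(s)\kappa_s\le-(1-\eta)N$. For the second part, note that
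\[\sum_sb_s^2\,\E\big(1-\phi(s)f_g(s)\big)^2\le\sum_sb_s^2(\ell_s^2+\sigma_s^2)\le N+\delta_0\,O_*(\eps^2M)\le(1+\eta)N.\]
Cauchy--Schwarz now gives $(1-2\eta)N\le\sqrt{2\MI(1+\eta)N}$, so
\begin{equation}\label{eq:NI}
N\le(2+O(\eta))\,\MI.
\end{equation}

It remains to bound $\MI$. A character drawn from $\hat\phi$ independently of $\zeta$ is a competitor, so $\mathcal J(\chi)\ge-\mu\,\cE(\phi)$. Also, $\E\ip by=\E\ip b{y-g}\le\|b\|_2\sqrt{2\MI}$. Therefore
\[\E\,\cE(\chi)\le\cE(\phi)+\|b\|_2\sqrt{2\MI}/\mu.\]
Since $\|b\|_2\le\sqrt N/\ell_0$, we have $\theta_0\|b\|_2/\mu\le\eps^2M/(K\eta^2\sqrt N)\le\eta\sqrt N$. Gibbs' inequality gives $\Ent(\chi)\le\Phi(\theta_0H)+\theta_0\E\,\cE(\chi)$, while $\Ent(\chi\mid\zeta)\ge\Ent(\phi)\ge\Phi(\theta_1H)$. Subtracting,
\[\MI\le\Delta+\eta\eps^2M+\eta\sqrt{2\MI N}.\]
Together with \eqref{eq:NI}, this yields $N\le2\Delta+O(\eta\eps^2M)$.
\end{proof}

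\subsection{Spectral Approximation for Bounded Weights}\label{sec:bounded}

We now prove Proposition~\ref{prop:window}. Put $\eps'=(1+\eta)\eps$.

\paragraph{Choosing the probabilities.}
For a given response, consider $p_s=\eta+\nu_s^2/\eps^2$. Lemma~\ref{lem:key} gives $\sum_sp_s\le m$, where $m=c\Delta/\eps^2+O(\eta M)$ does not depend on the response. By \eqref{eq:cost},
\[\sum_s\frac{w_s\kappa_s}{\sqrt{p_s}}-\eps'\bar\cE\le0.\]
The left side is convex in $p$ and affine in the response. By the minimax theorem, there is a single $p\in[\eta,\infty)^{T_0}$ with $\sum_sp_s\le m$ such that
\begin{equation}\label{eq:rates}
\sum_sa_s\kappa_s\le\eps'\bar\cE\quad\text{for every response,}\qquad\text{where }a_s=w_s/\sqrt{p_s}\le R/\sqrt\eta.
\end{equation}
Let $\xi_s$ be independent Bernoulli variables with means $q_s=\min(p_s,1)$, and put
\[x_s=(1-\eta)\,w_s\,(\xi_s/q_s-1).\]
Then $\E x_s=0$, $\E x_s^2\le a_s^2$, and $-(1-\eta)w_s\le x_s\le w_s/\eta$.

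Let $\lambda=R\Lambda/(\sqrt\eta\,\delta_0)$ and $\beta=K\eps$. For $z\in[-1,1]^{T_0}$ and $u\in\R^{T_0}$, define
\[V_z(u)=\max_{f\in\cP}\Big\{\ip uf-\eps'\cE(f)-\lambda\eps\|f-z\|_2^2-D(f)/\beta\Big\}.\]

\begin{lemma}\label{lem:local}
For every $z$ and both choices of sign, $\E V_z(\pm x)\le5\eps M/K$.
\end{lemma}

\begin{proof}
First consider the Gaussian input $ag=(a_sg_s)_s$, and let $f_g$ be the maximizer. By (P5), $0\le\partial_sf_g(s)\le\Lambda\eps$. If $\E V_z(ag)\ge0$, then
\[\lambda\eps\,\E\|f_g-z\|_2^2\le\sum_sa_s\kappa_s\le\frac R{\sqrt\eta}\Lambda\eps M=\lambda\eps\delta_0M,\]
so $f_g$ is a response and \eqref{eq:rates} applies. In either case, $\E V_z(ag)\le2\eps'M/K\le4\eps M/K$.

To pass from $ag$ to $\pm x$, we approximate $V_z$ by a smooth function. Let $k=\lceil\eps^{-1/3}\rceil$. For a matrix $B$, let $\overline B$ be the average of the $k$ operators on $(\R^G)^{\otimes k}$ that apply $B$ to a single factor. Put $Y_s=\overline{\Id-L_s}$, and define
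\begin{align*}
X(u)&=\sum_su_sY_s-\eps'\overline H-\lambda\eps\sum_s(Y_s-z_s\Id)^2,\\
U(u)&=\frac1{k\beta}\ln\tr\exp\big(k\beta X(u)+\ln\omega^{\otimes k}\big)=\max_\varrho\Big\{\tr\varrho X(u)-\frac{D(\varrho\|\omega^{\otimes k})}{k\beta}\Big\}.
\end{align*}
The last equality is the Gibbs variational principle, with $\varrho$ ranging over density matrices.

Taking $\varrho=\rho_f^{\otimes k}$, under which $Y_s$ has variance at most $1/k$, gives $U\ge V_z-\lambda\eps M/k$. Conversely, the maximizing $\varrho$ is a real combination of tensor products of the matrices $A_x$. So the average of its $k$ marginals is $\rho_f$ for some $f\in\cP$. Subadditivity and concavity of entropy give $D(\varrho\|\omega^{\otimes k})\ge kD(f)$, and $\tr\varrho(Y_s-z_s\Id)^2\ge(f(s)-z_s)^2$. Hence $U\le V_z$.

For symmetric matrices $B$ and $C$, Duhamel's formula and H\"older's inequality give
\[\Big|\frac{d^j}{dt^j}\tr e^{B+tC}\Big|\le\|C\|^j\tr e^{B+tC}.\]
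Therefore $|\partial^3U/\partial u_s^3|\le6(k\beta)^2$. Replace $\pm x_s$ by $a_sg_s$ one coordinate at a time, expanding around $u_s=0$. The first-order terms vanish. The second-order terms have the favorable sign, because $U$ is convex and $\E x_s^2\le a_s^2$. Thus $\E U(\pm x)\le\E U(ag)+O_*(k^2\eps^2M)$. Altogether, $\E V_z(\pm x)\le\E V_z(ag)+O_*(\eps^{4/3}M)$, which proves the lemma for small $\eps$.
\end{proof}

Next we remove the dependence on $z$. Let $\cQ=\{f\in\cP:D(f)\le2\eps^2M\}$. By \eqref{eq:budget}, $\phi\in\cQ$.

\begin{lemma}\label{lem:pairs}
There is an outcome of $\xi$ such that $\sum_s\xi_s\le(1+\eta)m$ and, for all $f,f'\in\cQ$,
\begin{equation}\label{eq:pairs}
\ip x{f-f'}\le\eps'\big(\cE(f)+\cE(f')\big)+\eta^2\|f-f'\|_1+112\,\eta^5\eps M.
\end{equation}
\end{lemma}

\begin{proof}
Gaussian integration by parts and (P5) give $\E\max_{f\in\cP}\{\ip gf-D(f)/\eps\}\le\eps M$. Hence
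\begin{equation}\label{eq:width}
\E\sup_{f\in\cQ}\ip gf\le3\eps M.
\end{equation}
Call a pair $f,f'\in\cQ$ \emph{close} if $\|f-f'\|_1\le\sqrt\eps M$. By symmetrization, the contraction principle, and \eqref{eq:width}, we have $\E\sup_{f,f'\in\cQ}\ip x{f-f'}=O_*(\eps M)$. So, with probability at least $1-\eta/4$, this supremum is at most $\eta^2\sqrt\eps M$. In that event \eqref{eq:pairs} holds for all pairs that are not close.

Let $Z$ be the supremum of $\ip x{f-f'}-\eps'(\cE(f)+\cE(f'))$ over close pairs, and put $r=(\lambda K)^{-1/2}$. By \eqref{eq:width} and Sudakov's inequality, the restriction of $\cQ$ to $T_0$ contains an $r\sqrt M$-net $\mathcal N$ with $\ln|\mathcal N|=O_*(\eps^2M)$. Then $Z=\max_{z\in\mathcal N}Z_z$, where $Z_z$ is the supremum restricted to pairs with $\|f-z\|_2\le r\sqrt M$.

A close pair satisfies $\|f-f'\|_2^2\le2\sqrt\eps M\le r^2M$. So the pairs in $Z_z$ have $\|f'-z\|_2\le2r\sqrt M$, and
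\[Z_z\le V_z(x)+V_z(-x)+5\lambda\eps r^2M+4\eps M/K.\]
Lemma~\ref{lem:local} gives $\E Z_z\le19\eps M/K$. Moreover, $Z_z$ is a convex function of $x$ with Lipschitz constant $O(\eps^{1/4}\sqrt M)$. By convex concentration,
\[\E Z\le19\eps M/K+O_*\big(\eps^{1/4}\sqrt{M\ln|\mathcal N|}\big)\le20\eps M/K.\]
The pair $(\phi,\phi)$ shows that $Z\ge-8\eps M/K$ always. By Markov's inequality, $Z\le112\eps M/(\eta K)=112\eta^5\eps M$ with probability at least $1-\eta/4$.

Finally, $\sum_s\xi_s\le(1+\eta)m$ with probability at least $\eta/(1+\eta)>\eta/2$. So the three events have a common outcome.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:window}]
Fix the outcome from Lemma~\ref{lem:pairs}. We look for the change of weights in the compact convex set
\[\mathcal X=\Big\{x'\in\R^{T_0}:\ x'_s\ge-w_s\text{ for all }s,\quad\sum_s|x'_s-x_s|/w_s\le3\eta^2M\Big\}.\]
Let $\Psi=\{t(1-h):t\ge0,\ h\in\cP\}$. This is a convex cone, and $\cE[t(1-h)]:=t\,\cE(h)$ is linear on it.

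Take $\psi,\psi'\in\Psi$ with $\cE[\psi]+\cE[\psi']=\eta^3M$, and put $f=\phi e^{-\psi}$ and $f'=\phi e^{-\psi'}$. By (P2), $\cE(f)+\cE(f')\le(\eta^3+4\eta^6)M$. By (P3) and \eqref{eq:budget}, $f$ and $f'$ lie in $\cQ$. The mean value theorem gives
\[f(s)-f'(s)=\vartheta_s\big(\psi'(s)-\psi(s)\big)\qquad\text{with}\qquad\phi(s)e^{-\psi(s)-\psi'(s)}\le\vartheta_s\le1.\]
Since $H\succeq L(w)$ and $w\ge1$, we have $\sum_s(1-\vartheta_s)\le\cE(\phi)+\eta^3M\le2\eta^3M$. It follows that the vector
\[x'_s=\vartheta_s\big(x_s-\eta^2\sgn(f(s)-f'(s))\big)\]
lies in $\mathcal X$. By \eqref{eq:pairs},
\[\ip{x'}{\psi'-\psi}=\ip x{f-f'}-\eta^2\|f-f'\|_1\le(1+2\eta)\,\eps\,\eta^3M.\]

By the minimax theorem, a single $x'\in\mathcal X$ satisfies this bound for all such pairs $(\psi,\psi')$. Taking $\psi=0$ or $\psi'=0$ and rescaling, we get $|\ip{x'}{1-h}|\le(1+2\eta)\eps\,\cE(h)$ for every $h\in\cP$. (If $\cE(h)=0$, then $h=1$ on $T$ and both sides vanish.) By (P1), $\pm L(x')\preceq(1+2\eta)\eps H$.

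Set $w'=w+x'\ge0$. If $w'_s>2\eta w_s$, then $s\notin T_0$, or $\xi_s=1$, or $|x'_s-x_s|>\eta w_s$. The number of such $s$ is at most $\eta M+(1+\eta)m+3\eta M=c\Delta/\eps^2+O(\eta M)$.
\end{proof}

\subsection{Generalizing to Arbitrary Weights}

\begin{proposition}\label{prop:global}
For every $\eta>0$ there is $\eps_0(\eta)>0$ with the following property. If $\eps\le\eps_0(\eta)$, then every weighted Cayley graph $w$ of size $M$ has a $(1+\eta)\eps$-sparsifier $u+v$, where $0\le v\le\eta w$ and $u\ge0$ has size at most $c\ln|G|/\eps^2+\eta M$.
\end{proposition}

\begin{proof}
It suffices to prove this for small $\eta$, with $O(\eta)$ in place of $\eta$. Put $B=K^2/\eta$, $b=\lceil1/\eta\rceil$, and $R=B^{b-1}$. Some residue of $\lfloor\log_Bw_s\rfloor$ modulo $b$ is taken by at most $\eta M$ generators. After rescaling $w$, we may assume that this residue is $b-1$. We keep these generators unchanged. The others fall into the classes
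\[T_j=\{s:t_j\le w_s<Rt_j\},\qquad t_j=(RB)^j,\quad j\in\mathbb Z.\]
Let $H_j=\sum_{i\ge0}\eta^iL(w|_{T_{j+i}})$. Apply Proposition~\ref{prop:window} to each nonempty class, with weights $w|_{T_j}/t_j$ and Laplacian $H_j/t_j$, and scale back. The total error is at most $(1+2\eta)\eps\sum_jH_j\preceq(1+O(\eta))\eps L(w)$.

Since $H_j\succeq\eta H_{j+1}$, our choice of $B$ gives $\theta_0H_j/t_j\succeq\theta_1H_{j+1}/t_{j+1}$. Hence
\[0\le\Delta_j:=\Phi(\theta_0H_j/t_j)-\Phi(\theta_1H_j/t_j)\le\Phi(\theta_1H_{j+1}/t_{j+1})-\Phi(\theta_1H_j/t_j).\]
The right side telescopes, so $\sum_j\Delta_j\le\ln|G|$. Let $u$ consist of the coordinates whose new weight exceeds $2\eta w_s$, and let $v$ consist of the rest.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $n=\ln|G|$. For real $m>0$, let $e(m)$ be the least error with which every weighted Cayley graph over $G$ can be sparsified to size at most $m$. The zero vector shows that $e(m)\le1$, and $e(m)=0$ for $m\ge|G|$. So $Q=\sup_me(m)\sqrt{m/n}$ is finite.

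Fix $\delta\in(0,1/6]$, and put $\eta=\delta^3$ and $\eps^2=cn/((1-2\delta)m)$. There is $C(\delta)$ such that $m\ge C(\delta)n$ implies both $\eps\le\eps_0(\eta)$ and $(1+\eta)\eps+\eta\le1$. For such $m$, we sparsify a given graph in three steps.
\begin{enumerate}
\item Reduce it to size at most $m/\delta^2$, with error $e(m/\delta^2)$.
\item Apply Proposition~\ref{prop:global} to the result, obtaining $u+v$, where $u$ has size at most $(1-\delta)m$.
\item Replace $v$ by an $e(\delta m)$-sparsifier of size at most $\delta m$.
\end{enumerate}
The final size is at most $m$. Relative to the output of the first step, the last two steps have total error at most $(1+\eta)\eps+\eta\,e(\delta m)\le1$. Therefore
\[e(m)\le2e(m/\delta^2)+(1+\eta)\eps+\eta\,e(\delta m).\]
Multiplying by $\sqrt{m/n}$, we obtain
\begin{equation}\label{eq:rec}
e(m)\sqrt{m/n}\le(1+2\delta)\sqrt c+3\delta Q\qquad\text{for all }m\ge C(\delta)n.
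\end{equation}
First take $\delta=1/6$, and use $e(m)\le1$ for $m<C(1/6)n$. This gives $Q\le\max\{\sqrt{C(1/6)},\,4+Q/2\}$, so $Q$ is bounded by an absolute constant. For arbitrary $\delta$, \eqref{eq:rec} now reads $e(m)\le(\sqrt c+O(\delta))\sqrt{n/m}$ for $m\ge C(\delta)n$. This is the theorem.
\end{proof}

\subsection{Codes, Cuts, and Directed Cayley Graphs}\label{sec:cor}

\begin{proof}[Proof of Corollary~\ref{cor:codes}]
Over $\F_2^k$, the eigenvalue of $L_s$ on the character indexed by $v$ is $2$ if $\ip vs=1$, and $0$ otherwise. Take the columns of a generator matrix as generators, merging repeated columns. An $\eps$-sparsifier is then exactly a re-weighted set of coordinates that preserves the weight of every codeword to within a factor $1\pm\eps$. Now apply Theorems~\ref{thm:main} and~\ref{thm:lower}. For cuts, represent the edge $\{i,j\}$ by the generator $e_i+e_j$.
\end{proof}

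\begin{remark}
Both extensions considered in \cite{HLMPZ26} hold with our bounds. An inequality between Cayley Laplacians holds in every unitary representation of $G$, so a sparsifier works for all Schreier graphs of $G$ at once. Also, the number of arcs $(x,xs)$ leaving a set $U$ is $\mathbf 1_U^\top L_s\mathbf 1_U$. So directed Cayley graphs have cut sparsifiers with at most $\spn(G,\eps)$ directed generators.
\end{remark}

\section{Sparsifiers with Bounded Condition Number}

We now prove Theorem~\ref{thm:ultra}. Write $L_U=\sum_{s\in U}L_s$. The next lemma says that if generators use less than one bit of entropy each, then a constant fraction of them can be dropped.

\begin{lemma}\label{lem:drop}
For every $\gamma>0$ there is $\eta\in(0,1)$ with the following property. Let $|T|=M\ge1$, let $B$ be a Cayley Laplacian, and put $H=L_T+B$. If
\[\Delta:=\Phi(\eta H)-\Phi(H/\eta)\le(\ln2-\gamma)M,\]
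then some $U\subseteq T$ with $|U|\ge\eta M$ satisfies $L_U\preceq\eta^{-2}(L_{T\setminus U}+B)$.
\end{lemma}

\begin{proof}
Choose $k$ with $\ln(k+1)/k\le\gamma/4$, and take $\eta$ small in terms of $k$ and $\gamma$. Suppose that no such $U$ exists. Write $\cE^U(f)=\tr\rho_f(L_{T\setminus U}+B)$.

\paragraph{Separating any subset.}
For $U\subseteq T$, let $f_U$ minimize $\sum_{s\in U}f(s)+\cE^U(f)/\eta$ over the pointwise nonnegative $f\in\cP$. Comparing with $f=1$ gives $\cE^U(f_U)\le\eta M$. Comparing with $f_Ue^{-t(1-h)}$ as $t\to0$ gives
\[\sum_{s\in U}f_U(s)(1-h(s))\le\cE^U(h)/\eta\qquad\text{for all }h\in\cP.\]
So $U'=\{s\in U:f_U(s)\ge\eta\}$ satisfies $L_{U'}\preceq\eta^{-2}(L_{T\setminus U'}+B)$, which forces $|U'|<\eta M$. Hence
\begin{equation}\label{eq:sep}
\sum_{s\in U}f_U(s)\le2\eta M,\qquad\cE^U(f_U)\le\eta M.
\end{equation}

\paragraph{Accumulating entropy.}
Let $\rho_\phi\propto e^{-H/\eta}$. The computation behind \eqref{eq:budget} gives $\cE_H(\phi)\le\Delta/(\eta^{-1}-\eta)\le\eta M$, and
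\begin{equation}\label{eq:ceil}
\Ent(f)-\Ent(\phi)\le\Delta+\eta\,\cE_H(f)\qquad\text{for all }f\in\cP.
\end{equation}
Give each $s\in T$ an independent uniform label $t_s\in\{1,\dots,k\}$, and let $U_j=\{s:t_s\le j\}$. Define
\[F_0=\phi,\qquad\bar F_j=\E[F_{j-1}\mid U_j],\qquad F_j=\bar F_j\,f_{U_j}.\]
Thus $F_j$ is a function of $U_j$. By (P2), \eqref{eq:sep}, and induction,
\begin{equation}\label{eq:chain}
\E\,\cE^{U_j}(F_j)\le(j+1)\eta M,\qquad\sum_{s\in U_j}|F_j(s)|\le2\eta M.
\end{equation}

Condition on $U_j$. The indicators $\iota_s$ of the events $t_s=j$, for $s\in U_j$, are independent with mean $1/j$, and they determine $F_{j-1}$. The quantity $\Ent(\bar F_j)-\E[\Ent(F_{j-1})\mid U_j]$ is the mutual information between $\iota$ and a quantum system in the state $\rho_{F_{j-1}}$. By independence, the chain rule, and data processing, it is at least the sum of the mutual informations with the individual $\iota_s$. By (P4), the term for $s$ is at least
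\[\frac1j\,\kl\Big(\E[F_{j-1}(s)\mid U_j,\iota_s=1]\Bigm\|\bar F_j(s)\Big).\]
Now average over $U_j$. By (P3) and the joint convexity of $\kl$,
\[\E\,\Ent(F_j)-\E\,\Ent(F_{j-1})\ge\frac Mk\kl(a_j\|b_j),\]
where
\[a_j=\frac kM\,\E\sum_{s:\,t_s=j}F_{j-1}(s),\qquad b_j=\frac k{jM}\,\E\sum_{s\in U_j}F_{j-1}(s).\]
By \eqref{eq:chain}, $a_j\ge1-k^2\eta$ and $|b_j-a_j/j|\le2k\eta$. Since $\kl$ is lower semicontinuous, for small $\eta$ we have
\[\kl(a_j\|b_j)\ge\kl(1\|1/j)-\frac\gamma4=\ln\frac{2j}{j+1}-\frac\gamma4.\]
Summing over $j$ gives $\E\,\Ent(F_k)-\Ent(\phi)\ge(\ln2-\gamma/2)M$. But $\E\,\cE_H(F_k)\le3M$ by \eqref{eq:chain}, so \eqref{eq:ceil} bounds the same quantity by $(\ln2-\gamma+3\eta)M$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ultra}]
If $C^{-1}L(w)\preceq L(w')\preceq CL(w)$, then a multiple of $w'$ is an $\eps$-sparsifier with $\eps=(C^2-1)/(C^2+1)$. So we may lose any factor that depends only on $\delta$. By Theorem~\ref{thm:main}, we may start from size $O(\log|G|)$. It is then enough to remove a constant fraction of the generators, at the cost of a constant factor, whenever the size $M$ exceeds $(1+\delta)\log_2|G|$.

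Choose $\gamma$ with $\ln2/(\ln2-\gamma)=1+\delta/2$, and take $\eta$ from Lemma~\ref{lem:drop}. Put $\Gamma=3\eta^{-2}$, and round every weight to a power of $\Gamma^2$. Let $T_j$ be the set of generators of weight $\Gamma^{2j}$, and let $H_j=\sum_{i\ge0}\Gamma^iL_{T_{j+i}}$. Then $\eta H_j\succeq H_{j+1}/\eta$. By telescoping, the nonnegative numbers $\Phi(\eta H_j)-\Phi(H_j/\eta)$ sum to at most $\ln|G|$.

Hence the classes that violate the hypothesis of Lemma~\ref{lem:drop} contain at most $(1+\delta/2)\log_2|G|$ generators in total. Apply the lemma to each remaining class, with $B=H_j-L_{T_j}$. The union $U$ of the resulting sets has $|U|\ge\eta\delta M/(2+2\delta)$, and
\[L(w|_U)\preceq\eta^{-2}L(w|_{T\setminus U})+\eta^{-2}\sum_{i\ge1}\Gamma^{-i}L(w)\preceq\eta^{-2}L(w|_{T\setminus U})+\tfrac12L(w).\]
Therefore $L(w|_{T\setminus U})\preceq L(w)\preceq2(1+\eta^{-2})L(w|_{T\setminus U})$, as required.
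\end{proof}

\section{Sparsification Lower Bounds over $\F_2^k$}\label{sec:lower}

To prove Theorem~\ref{thm:lower}, we take $O(k)$ random generators. We show that a fixed weighting below the Gilbert--Varshamov bound is a sparsifier with probability only $e^{-\Omega(k^2)}$. This is small enough for a union bound over all weightings.

Put $\gamma=\delta/5$ and $m=\lfloor(1-5\gamma)k\ln2/I(\eps)\rfloor$. Choose $\tau>0$ such that
\[\eps+4\tau<1\qquad\text{and}\qquad(1-5\gamma)I(\eps+4\tau)<(1-4\gamma)I(\eps).\]
Let $s_1,\dots,s_M$ be independent and uniform in $\F_2^k$, where $M=Ck$. Choose the integer $C$ large, and then $\beta\in(0,\gamma/2)$ small. Hoeffding's inequality and a union bound show that, with probability $1-o(1)$:
\begin{enumerate}
\item[(a)] $|M^{-1}\sum_i\chi(s_i)|\le\tau$ for every nontrivial character $\chi$;
\item[(b)] any set of at most $\beta k$ of the $s_i$ is linearly independent.
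\end{enumerate}
For a probability vector $q\in\R^M$, write $b_q(\chi)=\sum_iq_i\chi(s_i)$.

\begin{lemma}\label{lem:bias}
Fix a sign $\varsigma\in\{\pm1\}$ and a probability vector $q$ with at most $m$ nonzero entries. The probability that \textup{(b)} holds and that $\varsigma b_q(\chi)<\eps+2\tau$ for every nontrivial $\chi$ is $e^{-\Omega(k^2)}$, uniformly in $q$.
\end{lemma}

\begin{proof}
Call $i$ \emph{heavy} if $q_i>1/(\beta k)$, and let $U$ be the rest of the support of $q$. There are fewer than $\beta k$ heavy indices. Condition on their vectors $s_i$, which we may assume are linearly independent. Let $r=\lceil(1-\gamma)k\rceil$. Choose characters $\chi_0,\dots,\chi_r$, independent over $\F_2$, such that on the heavy vectors $\chi_0$ equals $\varsigma$ and the others equal $1$. The vectors $v_j=(\chi_j(s_i))_{i\in U}$ are then independent and uniform in the group $\{\pm1\}^U$. Define
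\[h(y)=\varsigma\sum_{i\in U}q_iy_i+\sum_{i\notin U}q_i.\]
Every $\chi\in\chi_0\langle\chi_1,\dots,\chi_r\rangle$ is nontrivial and satisfies $\varsigma b_q(\chi)=h\big((\chi(s_i))_{i\in U}\big)$.

Let $A=\{y:h(y)\ge\eps+3\tau\}$. Under the product measure with coordinate means $\varsigma(\eps+4\tau)$, we have $\E h\ge\eps+4\tau$ and $h\le1$. So $A$ has probability at least $\tau$ under this measure. Its log-likelihood ratio against the uniform measure has mean $|U|\,I(\eps+4\tau)$ and variance $O(k)$. By Chebyshev's inequality, the density of $A$ is at least $e^{-mI(\eps+4\tau)-O(\sqrt k)}\ge2^{-(1-4\gamma)k}$.

Let $\alpha_j$ be the density of $A_j=A\cdot\langle v_1,\dots,v_j\rangle$. Given $A_j$, the expected density of $A_j\cap A_jv_{j+1}$ is $\alpha_j^2$. Hence $\alpha_{j+1}\ge(2-1/k)\alpha_j$, except with probability $k\alpha_j$. Put $\zeta=\tau^2\beta/9$ and $r_1=\lfloor(1-2\gamma)k\rfloor$. If $\alpha_{r_1}<e^{-\zeta k}$, then at least $\gamma k$ of the first $r_1$ steps were exceptional, since otherwise $\alpha_{r_1}>1$. This has probability at most $2^k(ke^{-\zeta k})^{\gamma k}=e^{-\Omega(k^2)}$.

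So assume $\alpha_{r_1}\ge e^{-\zeta k}$, and let $h^*(y)=\max\{h(yv):v\in\langle v_1,\dots,v_{r_1}\rangle\}$. Changing $y_i$ changes $h^*$ by at most $2q_i$, and $\sum_{i\in U}q_i^2\le1/(\beta k)$. By McDiarmid's inequality, for uniform $y$, a deviation of $\tau/2$ from the mean in either given direction has probability at most $e^{-\tau^2\beta k/8}<e^{-\zeta k}$. Since $h^*\ge\eps+3\tau$ on $A_{r_1}$, the mean of $h^*$ is at least $\eps+5\tau/2$. Consequently
\[\Pr_y\big[h^*(y)<\eps+2\tau\big]\le e^{-\zeta k}.\]
The vectors $v_0v_j$ with $r_1<j\le r$ are uniform, independent of each other, and independent of $h^*$. There are at least $\gamma k$ of them. So one of them has $h^*\ge\eps+2\tau$, except with probability $e^{-\zeta\gamma k^2}$. This gives a nontrivial character with $\varsigma b_q(\chi)\ge\eps+2\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
The probability vectors with at most $m$ nonzero entries have a $\tau$-net in $\ell_1$ of size at most $2^M(3/\tau)^m=e^{O(k)}$. By Lemma~\ref{lem:bias}, there is a choice of $s_1,\dots,s_M$ satisfying (a), (b), and the following: every such $q$ has nontrivial characters $\chi,\chi'$ with $b_q(\chi)\le-\eps-\tau$ and $b_q(\chi')\ge\eps+\tau$.

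By (b), the $s_i$ are distinct and nonzero. Suppose the unweighted Cayley graph on these generators had an $\eps$-sparsifier of size at most $m$, proportional to $q$. Comparing eigenvalues on $\chi$ and $\chi'$, and using (a), we would get
\[\frac{1+\eps+\tau}{1-\eps-\tau}\le\frac{1-b_q(\chi)}{1-b_q(\chi')}\le\frac{(1+\eps)(1+\tau)}{(1-\eps)(1-\tau)}.\]
The right side equals $(1+x)/(1-x)$ for $x=(\eps+\tau)/(1+\eps\tau)<\eps+\tau$, which is a contradiction. Hence $\spn(\F_2^k,\eps)\ge m+1$.
\end{proof}

\end{document}
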